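# The Exponential Time Hypothesis for PPAD, and Perfect Zero Knowledge, from SIS

Claude

*Autonomous unpublished manuscript*

## Abstract

We derive the Exponential Time Hypothesis for PPAD from the exponential hardness of Ring-SIS with polylogarithmic modulus. To our knowledge, this is the first derivation of the hypothesis from a cryptographic assumption. By a theorem of Rubinstein, the same assumption rules out a polynomial-time approximation scheme for two-player Nash equilibria. We also construct perfect zero-knowledge arguments for NP, with a strictly polynomial-time prover, from the polynomial hardness of worst-case lattice problems.

Both results rest on an exact cancellation. After a random change of columns, a sufficiently wide matrix modulo $q$ maps equally many even and odd Boolean vectors to every target. We turn this identity into an End-of-Line instance of quasilinear size, using sumcheck trees whose leaves cancel in pairs. An error-correcting code then merges the exponentially many sources of the instance into one.

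## 1 Introduction

Perfect zero knowledge requires two distributions to be exactly equal. Proving such an equality means showing that exponentially many terms cancel. For example, the perfect zero-knowledge PCPs of Gur, O'Connor and Spooner [GOS24] mask the sumcheck protocol with a function whose values cancel in pairs under an efficient involution.

Exact cancellation also underlies the class PPAD [Pap94], which captures the computation of Nash equilibria [DGP09, CDT09]. Its defining problem, End-of-Line, is total because a graph of directed paths has exactly as many sinks as sources. In both subjects it is difficult to find exact identities that coexist with computational hardness.

**Hardness of PPAD.** PPAD is hard assuming obfuscation [BiPR15], subexponential LWE [JKKZ21], or polynomial LWE together with a second assumption [BCH+22, CFJW25]. It is also hard relative to a random oracle [FGG+26]. A recent manuscript announces hardness from the Short Integer Solution problem (SIS) [SIS26].

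Many lower bounds for equilibria need a much stronger statement, proposed by Babichenko, Papadimitriou and Rubinstein [BaPR16].

> **PPAD-ETH.** For some constant $c$, End-of-Line instances of length $M$ cannot be solved in time $O(2^{M/\log^c M})$.

Under this hypothesis, Rubinstein [Rub16] showed that the quasi-polynomial algorithm for approximate Nash equilibria [LMM03] is essentially optimal. Here $M$ is the total length of the circuits describing the instance. The known constructions from obfuscation and proof systems increase this length polynomially, so they give at most $2^{M^\delta}$ hardness for some $\delta<1$.

**Perfect zero-knowledge arguments.** Statistical zero-knowledge arguments for NP follow from any one-way function [HNO+09]. Perfect ones have been built from number-theoretic assumptions [BCC88] and from one-way permutations [NOVY98, DLM+26]. The usual lattice commitments rely on the leftover hash lemma, and hide only statistically.

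These two situations lead to one question:

> *Can the hardness of a natural problem be transferred to an exact counting identity, with almost no loss?*

### 1.1 Our results

We answer this question for SIS [Ajt96]. A *solution* for $A\in\mathbb Z_q^{n\times w}$ is a nonzero $z\in\{-1,0,1\}^w$ with $Az=0$. Throughout the paper,
$$k:=\lceil\log_2(2q)\rceil,\qquad m:=8qkn,\qquad w:=km .$$

In *Ring-SIS* [LM06, PR06], the input consists of uniform elements $a_1,\dots,a_{w/n}$ of $\mathbb F_q[X]/(f_n)$, where $f_n$ is monic of degree $n$. The task is to find $z_i$ with coefficients in $\{-1,0,1\}$, not all zero, such that $\sum_i a_iz_i=0$.

**Assumption 1 (Exponential Ring-SIS).** There are a constant $c$, odd primes $q(n)=O(\log^c n)$ and polynomials $f_n$, both computable in time $\mathrm{poly}(n)$, with the following property. No randomised algorithm running in time $2^{n/\log^c n}$ solves Ring-SIS with probability $1/2$ for all large $n$.

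**Theorem 1.** *Assumption 1 implies PPAD-ETH, even against randomised algorithms.*

Together with [Rub16, Theorem I.2], this gives the following.

**Corollary 2.** *Under Assumption 1, there is a constant $\varepsilon>0$ such that finding an $\varepsilon$-approximate Nash equilibrium of an $N\times N$ game requires time $N^{\log^{1-o(1)}N}$.*

The underlying reduction (Theorem 6.1) works for **every** matrix computed by a linear circuit of quasilinear size and polylogarithmic depth. Worst-case hardness for any such family therefore suffices. Examples include Toeplitz matrices and sparse matrices.

**Remark 1.1 (On the assumption).** Assumption 1 asks for a SWIFFT-style hash function [LMPR08], with polylogarithmic modulus and compression factor, to have nearly exponential collision resistance. The best attacks we know, of generalised birthday type [Wag02], take time $2^{\Omega(n/\log\log n)}$. The modulus is too small for the known reductions from worst-case lattice problems. Corollary 6.5 gives an alternative assumption, in terms of Ring-LWE.

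Our second result needs only polynomial, worst-case hardness.

**Theorem 3 (Informally stated, see Theorem 7.1).** *Suppose that, for some $\varepsilon>0$, the shortest independent vectors problem (SIVP) is hard to approximate within $n^{3/2+\varepsilon}$. Then there are two-message perfectly hiding commitments, and perfect zero-knowledge arguments for NP.*

The honest parties run in strict polynomial time and need no trusted setup. Hiding holds for every key that a malicious receiver may choose. The completeness error is exponentially small, but not zero.

**Remark 1.2 (Closest earlier work).** We know [SIS26] only by its title, as cited in [BFHS26], and its methods may overlap with ours. We do not claim PPAD hardness from SIS as new. Our claims concern the quasilinear size of the reduction, its consequences, and Theorem 3.

Covering characters to obtain zero sums is an idea of van Emde Boas and Kruyswijk [EK69]. Our modular counting step is the Chevalley–Warning proof of Olson's theorem [Ols69], which Göös, Kamath, Sotiraki and Zampetakis [GKSZ20] used to relate SIS to $\mathsf{PPA}_q$.

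## 2 Techniques

Let $B\in\mathbb F_q^{n\times m}$, and write $\sigma(r):=(-1)^{|r|}$ for $r\in\{0,1\}^m$. Suppose that every $s\in\mathbb F_q^n$ is orthogonal to some column of $B$. Then
$$q^n\sum_{r}\sigma(r)\,\mathbf 1[Br=0]=0. \tag{1}$$

To see this, write $q^n\mathbf 1[Br=0]$ as a sum over $s$ of a function of $\langle s,Br\rangle$. Each $s$ has a coordinate of $r$ that does not affect this inner product. Flipping that coordinate cancels the terms in pairs.

**From cancellation to flows.** All partial sums over $s$ are easy to compute. We arrange them in a tree, as in a sumcheck PCP, and regard each as an amount of flow along an edge. Joining the cancelling leaves gives a flow whose only unbalanced vertices are the Boolean vectors in the kernel of $B$.

**Too many sources.** The trivial vector $r=0$ emits $q^n$ units. End-of-Line permits only one known source, since any other source is a valid answer. We must therefore divide (1) by $q^n$.

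We use a second flow for this. Its root emits one unit, and the imbalance at every non-solution is a multiple of $q^n$. A scaled copy of the first flow then cancels each such imbalance.

**Keeping the size quasilinear.** The Chevalley–Warning polynomial gives a flow of the second kind, but with divisibility by $q$ only. Composing it $n$ times would make the vertex labels quadratically long.

Instead, we encode $Br$ with a code of length $8n$ and distance $n$. Each nonzero symbol contributes a factor $q$, while the degree grows by only a constant factor. To expand the resulting polynomial in quasilinear size, we follow paths through the circuit for $B$ and never write out its entries.

**Perfect hiding.** The same cancellation shows that $Br$ is independent of the parity of $r$. This gives a commitment that hides perfectly whenever the columns have the covering property. The sender cannot test that property. However, the discrepancy caused by its failure is an explicit sum over $s$. The sender samples this sum with the opposite sign, at exactly the right probability.

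## 3 Preliminaries

We write $e_i$ for the $i$-th unit vector, $\mathrm{wt}$ for Hamming weight, and $\varnothing$ for the empty string.

**End-of-Line.** An instance consists of Boolean circuits $\mathsf S,\mathsf P$ with $\mathsf P(0)=0\ne\mathsf S(0)$. A solution is a string $x$ with $\mathsf P(\mathsf S(x))\neq x$, or a nonzero $x$ with $\mathsf S(\mathsf P(x))\ne x$.

**Linear circuits.** Each node $g$ of a linear circuit over $\mathbb F_q$ is either an input or a gate $\alpha_{g,0}\,g_0+\alpha_{g,1}\,g_1$. Here $g_0,g_1$ are earlier nodes and the coefficients are constants. The size counts all nodes, including inputs. We use three standard facts.

**Fact 3.1** ([CK91]; [GG13, §9.1]). Over $\mathbb F_q$, the following maps have efficiently constructible linear circuits of size $n\,\mathrm{polylog}\,n$ and depth $\mathrm{polylog}\,n$:

- multiplication by a fixed Toeplitz matrix with $O(n)$ rows and columns;
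- multiplication by a fixed element modulo a monic polynomial of degree $n$.

**Fact 3.2 (Transposition).** A linear circuit of size $S$ for a matrix $B$ with $n$ rows efficiently yields one of size $O(S+n)$ for $B^{\mathsf T}$.

**Fact 3.3.** The following tasks have efficiently constructible Boolean circuits of size quasilinear in their total input and output length:

- sorting, and computing prefix sums;
- integer division, and multiplying a list of integers;
- looking up a batch of addresses in a table.

For the last task, sort the entries and requests together by address. Then copy each entry to the requests that follow it, and sort back.

**Worst-case hardness.** We use the following special case of [MP13, Theorem 1].

**Theorem 3.4.** *Fix $\delta>0$, and let $q,w\le\mathrm{poly}(n)$ satisfy $q\ge\sqrt w\cdot n^\delta$. Finding a solution for uniform $A\in\mathbb Z_q^{n\times w}$ with non-negligible probability is at least as hard as approximating SIVP in dimension $n$, in the worst case, within $\tilde O(\sqrt{wn})$.*

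## 4 Exact cancellation for SIS

In this section we prove the identity behind both results. Here $q$ is an odd prime or a power of two. Set $h:=1$ in the first case and $h:=q/2$ in the second. Define $\chi\colon\mathbb Z_q\to\mathbb Z$ by
$$\chi(x):=\mathbf 1[x=0]-\mathbf 1[x=h].$$

**Definition 4.1.** A vector $s\in\mathbb Z_q^n$ ***escapes*** $B\in\mathbb Z_q^{n\times m}$ if every coordinate of $s^{\mathsf T}B$ is nonzero.

**Lemma 4.2.** *For all $v\in\mathbb Z_q^n$, we have $\sum_s\chi(\langle s,v\rangle)=q^n\mathbf 1[v=0]$. Moreover, for all $B$ and all $c\in\mathbb Z_q^n$,*
$$\sum_{r\in\{0,1\}^m}\sigma(r)\,\mathbf 1[Br=c]=q^{-n}\sum_{s\text{ escapes }B}\ \sum_{r\in\{0,1\}^m}\sigma(r)\,\chi(\langle s,Br-c\rangle).$$

*Proof.* The first claim is clear for $v=0$. For $v\neq0$ and uniform $s$, the value $\langle s,v\rangle$ is uniform on a nontrivial subgroup of $\mathbb Z_q$. Every such subgroup contains both $0$ and $h$, so the sum vanishes.

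Now apply the first claim to $v=Br-c$ and exchange the sums. If $(s^{\mathsf T}B)_i=0$, then flipping $r_i$ preserves $\langle s,Br-c\rangle$ and negates $\sigma(r)$. Such an $s$ contributes zero. ∎

Next we randomise an arbitrary matrix so that escape is unlikely.

> **Construction 4.3.** Split $A\in\mathbb Z_q^{n\times w}$ into blocks $A_1,\dots,A_m$ of $k$ columns each. Let $\tau=(u_i,u_i')_{i\in[m]}$, where $u_i,u_i'\in\{0,1\}^k$.
>
> 1. Set $z_i:=u_i-u_i'$ if $u_i\ne u_i'$, and $z_i:=e_1$ otherwise.
> 2. Let $Z_\tau$ be the $w\times m$ block-diagonal matrix with blocks $z_1,\dots,z_m$.
> 3. Set $A_\tau:=AZ_\tau$.

**Lemma 4.4.** *For every $A$, the following hold.*

1. *If $r\in\{-1,0,1\}^m$ is nonzero and $A_\tau r=0$, then $Z_\tau r$ is a solution for $A$.*
2. *For every $s$, $\Pr_\tau[s\text{ escapes }A_\tau]\le(2q)^{-4n}$.*

*Proof.* The first item holds because the columns of $Z_\tau$ are nonzero ternary vectors with disjoint supports.

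For the second, note that two independent, identically distributed elements of $\mathbb Z_q$ agree with probability at least $1/q$. Hence
$$\Pr[\langle s,A_iz_i\rangle=0]\ \ge\ \Pr[\langle s,A_iu_i\rangle=\langle s,A_iu_i'\rangle]-\Pr[u_i=u_i']\ \ge\ \frac1q-2^{-k}\ \ge\ \frac1{2q}.$$
The blocks are independent, so $s$ escapes with probability at most $e^{-m/(2q)}=e^{-4kn}\le(2q)^{-4n}$. ∎

## 5 Succinct flows

In this section we show how to pass from cancelling sums to End-of-Line.

**Definition 5.1.** A ***flow*** on a finite set $V$ of strings is a function $F\colon V\times V\to\mathbb Z$ with $F(u,v)=-F(v,u)$. The ***excess*** at $v$ is $\partial F(v):=\sum_uF(v,u)$.

The flow has ***size $M$*** if a Boolean circuit of size $M$, counting input and output wires, does the following. On input $v$, it decides whether $v\in V$. If so, it lists the pairs $(u,F(v,u))$ with $F(v,u)\neq0$, in fixed-width slots and with values in binary.

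The following is the usual splitting argument for unbalanced graphs (cf. [BCE+98, GH21]).

**Lemma 5.2.** *Given a flow of size $M$ and a vertex $\rho$ of excess $1$, one can efficiently construct an End-of-Line instance of length $M\,\mathrm{polylog}\,M$. Each of its solutions efficiently yields a vertex $v\ne\rho$ with nonzero excess.*

*Proof.* A *unit* is a triple $(u,v,i)$ with $1\le i\le F(u,v)$. We say that it leaves $u$ and enters $v$. At each vertex, number the entering units consecutively, following the order of that vertex's list. Number the leaving units in the same way.

Make the $j$-th leaving unit the successor of the $j$-th entering unit, whenever both exist, and define predecessors to match. A missing successor or predecessor is represented by the unit itself. Strings that are not units are fixed by both circuits. Each circuit needs $O(1)$ evaluations of the flow and some prefix sums, so it has the stated size.

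A unit without a successor enters a vertex of negative excess. A unit without a predecessor leaves a vertex of positive excess, and exactly one such unit leaves $\rho$. Relabel that unit as $0$, by XORing all labels with its label. Every solution then gives an unbalanced vertex other than $\rho$.

If the distinguished unit has no successor, then it already enters the required vertex, and any instance will do. ∎

Our flows will all be built from sumcheck trees with paired leaves.

**Lemma 5.3.** *Let $Y$ be a finite alphabet and let $H\ge1$. Suppose that $W\colon\{0,1\}^m\times Y^{\le H}\to\mathbb Z$ and $\iota\colon Y^H\to[m]\cup\{\bot\}$ satisfy:*

1. *$W(r,y)=\sum_{a\in Y}W(r,ya)$ whenever $|y|<H$;*
2. *$W(r,y)=W(r\oplus e_{\iota(y)},y)$ whenever $|y|=H$ and $\iota(y)\ne\bot$.*

*Then there is a flow on the pairs $(r,y)$ with excess $\sigma(r)W(r,\varnothing)$ at $(r,\varnothing)$. Every other vertex has excess zero, except possibly the leaves with $\iota(y)=\bot$. The list at a vertex is computed using $O(|Y|)$ evaluations of $W$ and $\iota$.*

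*Proof.* Send $\sigma(r)W(r,ya)$ from $(r,y)$ to $(r,ya)$. From each leaf with $\iota(y)\ne\bot$, send $\sigma(r)W(r,y)$ to $(r\oplus e_{\iota(y)},y)$.

The second rule is antisymmetric, by condition 2 and because the flip negates $\sigma$. It balances each paired leaf. Condition 1 balances the internal vertices and gives the excess at $(r,\varnothing)$. ∎

## 6 A quasilinear reduction to End-of-Line

In this section we prove our main theorem. We write $O^*(S)$ for $S\cdot\mathrm{poly}(q,D,\log S)$.

**Theorem 6.1.** *Let $q$ be an odd prime, and let $A\in\mathbb F_q^{n\times w}$ be given by a linear circuit of size $S$ and depth $D$. A randomised algorithm running in time $\mathrm{poly}(S,q)$ outputs an End-of-Line instance of length $O^*(S)$. With probability at least $1-2^{-n}$, every solution of this instance efficiently yields a solution for $A$.*

The reduction samples a uniform $\tau$ and sets $B:=A_\tau$. Since $S\ge w\ge m$, the matrix $B$ has a circuit of size $O(S)$ and depth $D+1$. The reduction also samples a uniform Toeplitz matrix $T\in\mathbb F_q^{8n\times n}$.

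We call $(\tau,T)$ ***good*** if no vector escapes $B$, and $\mathrm{wt}(Tv)\ge n$ for every nonzero $v\in\mathbb F_q^n$.

**Claim 6.2.** *The pair $(\tau,T)$ is good with probability at least $1-2^{-n}$.*

*Proof.* By Lemma 4.4, some vector escapes with probability at most $q^n(2q)^{-4n}\le16^{-n}$.

For fixed $v\ne0$, the map from the diagonals of $T$ to $Tv$ is linear and in echelon form. It is therefore onto, and $Tv$ is uniform. Thus $\Pr[\mathrm{wt}(Tv)<n]\le2^{8n}q^{-7n}$. A union bound over $v$ gives $(2^8/q^6)^n\le0.36^n$. Finally, $16^{-n}+0.36^n\le2^{-n}$. ∎

### 6.1 A flow with many sources

**Lemma 6.3.** *There is a flow $F_{\rm cov}$ of size $O^*(S)$ with a root of excess $q^n$. If $(\tau,T)$ is good, then every other unbalanced vertex yields a nonzero $r\in\{0,1\}^m$ with $Br=0$.*

*Proof.* We apply Lemma 5.3 with $Y=\mathbb F_q$ and $H=n$. For $y\in\mathbb F_q^j$, define
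$$W(r,y):=\sum_{s\in\mathbb F_q^n\text{ extending }y}\chi(\langle s,Br\rangle).$$
Let $\iota(s)$ be the least $i$ with $(s^{\mathsf T}B)_i=0$, or $\bot$ if there is none.

**Correctness.** Both conditions of Lemma 5.3 follow from the definitions. By Lemma 4.2, the excess at $(r,\varnothing)$ is $\sigma(r)q^n\mathbf 1[Br=0]$. We take $(0,\varnothing)$ as the root. If the pair is good, then $\iota$ never equals $\bot$, so all remaining vertices are balanced.

**Efficiency.** Put $v=Br$. If $v_i\neq0$ for some $i>j$, then $\langle s,v\rangle$ is uniform over the extensions $s$ of $y$, and $W(r,y)=0$. Otherwise,
$$W(r,y)=q^{n-j}\chi\Big(\sum_{i\le j}y_iv_i\Big).$$
So $W$ needs one multiplication by $B$ and some arithmetic on $O(n\log q)$ bits. The map $\iota$ needs one multiplication by $B^{\mathsf T}$. Facts 3.2 and 3.3 give the size bound. ∎

### 6.2 A flow with one source and divisible excesses

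**Lemma 6.4.** *There is a flow $F_{\rm div}$ of size $O^*(S)$ with a root of excess $1$. If $(\tau,T)$ is good, then every other vertex whose excess is not divisible by $q^n$ yields a nonzero $r\in\{0,1\}^m$ with $Br=0$.*

*Proof.* Let $d:=8n(q-1)$, so that $d<m$. Build a linear circuit $\Gamma$ with inputs $r_0,r_1,\dots,r_m$. It first computes $TBr$ from $r=(r_1,\dots,r_m)$. It then uses one more gate for each of the $d$ outputs
$$r_0+t\cdot(TBr)_j,\qquad j\in[8n],\quad t\in\{1,\dots,q-1\}.$$
By Fact 3.1, $\Gamma$ has size $O^*(S)$ and depth $D'\le D+\mathrm{polylog}\,S$.

Lift all coefficients to $\{0,\dots,q-1\}$, fix $r_0=1$, and evaluate $\Gamma$ **over the integers** on $r\in\{0,1\}^m$. Write $\mathrm{val}_g(r)$ for the value of node $g$, which lies between $0$ and $(2q)^{D'}$. Let $P(r)$ be the product of the $d$ output values.

We have $P(0)=1$. If $(TBr)_j\ne0$ in $\mathbb F_q$, then one of the outputs with index $j$ is divisible by $q$. Hence
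$$q^{\mathrm{wt}(TBr)}\text{ divides }P(r). \tag{2}$$

We now expand $P$ along the paths of $\Gamma$. Regard each input $g$ as the gate $1\cdot g+0\cdot g$. A binary string then describes a walk from any node: on bit $a$, move from $g$ to $g_a$ and collect the coefficient $\alpha_{g,a}$. Every walk of $D'$ steps from an output ends at an input.

Take $Y=\{0,1\}$ and $H=dD'$. Cut $y\in Y^{\le H}$ into $d$ consecutive pieces of length $D'$, allowing the last pieces to be incomplete or empty. The $i$-th piece describes a walk from the $i$-th output. Let $g(i,y)$ be its endpoint, and let $\alpha(i,y)$ be the product of its coefficients. Define
$$W(r,y):=\prod_{i=1}^d\alpha(i,y)\,\mathrm{val}_{g(i,y)}(r).$$
For $|y|=H$, let $\iota(y)$ be the least $j\in[m]$ such that no walk ends at the input $r_j$. Such a $j$ exists because $d<m$.

**Correctness.** Appending a bit to $y$ extends one walk by one step. Condition 1 of Lemma 5.3 is therefore the gate equation
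$$\mathrm{val}_g=\alpha_{g,0}\mathrm{val}_{g_0}+\alpha_{g,1}\mathrm{val}_{g_1}.$$
At a leaf, $W(r,y)$ is a constant times a product of inputs other than $r_{\iota(y)}$. This gives condition 2.

The resulting flow has excess $\sigma(r)P(r)$ at $(r,\varnothing)$, and excess zero elsewhere. Its root $(0,\varnothing)$ has excess $1$. If $q^n\nmid P(r)$, then (2) gives $\mathrm{wt}(TBr)<n$. For a good pair, this forces $Br=0$.

**Efficiency.** We compute $W(r,y)$ in three steps.

1. Evaluate $\Gamma$ over the integers. Each value has $O(D'\log q)$ bits.
2. Follow all $d$ walks in parallel for $D'$ rounds. Each round is a batch of $d$ lookups in the table of gates. One more batch retrieves the values at the endpoints.
3. Multiply the $d$ factors, whose total length is $O(dD'\log q)$.

To compute $\iota$, sort the endpoints and find the first missing input. By Fact 3.3, each of these operations has size $O^*(S)$. Vertex labels have $O(m+dD')=O^*(S)$ bits. ∎

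### 6.3 Proofs of Theorems 6.1 and 1

*Proof of Theorem 6.1.* Let $X$ be the set of non-root vertices of $F_{\rm div}$ whose excess is a nonzero multiple of $q^n$. For each $x\in X$, take a fresh copy of $F_{\rm cov}$ and multiply it by the integer
$$\lambda_x:=-\partial F_{\rm div}(x)/q^n.$$
Identify the root of this copy with $x$, and label its other vertices $(x,u)$. Let $F$ be the sum of $F_{\rm div}$ and all these copies.

**Correctness.** The root of $F_{\rm div}$ still has excess $1$. Each $x\in X$ now has excess $\partial F_{\rm div}(x)+\lambda_xq^n=0$. Every other unbalanced vertex of $F$ is of one of two kinds:

- a non-root vertex of $F_{\rm div}$ whose excess is not divisible by $q^n$;
- a pair $(x,u)$, where $u$ is an unbalanced non-root vertex of $F_{\rm cov}$.

Suppose that $(\tau,T)$ is good. By Lemmas 6.4 and 6.3, either kind yields a nonzero Boolean $r$ with $Br=0$. By Lemma 4.4, $Z_\tau r$ is a solution for $A$. Claim 6.2 bounds the probability that the pair is not good.

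**Efficiency.** Recognising a vertex of $F$ and computing its list takes $O(1)$ evaluations of the two flows, one division and $O(q)$ multiplications. All integers involved have $O^*(S)$ bits. So $F$ has size $O^*(S)$, and Lemma 5.2 completes the proof. ∎

*Proof of Theorem 1.* Let $c,q,f_n$ be as in Assumption 1. By Fact 3.1, the map $(z_i)\mapsto\sum_ia_iz_i$ has a linear circuit of size $n\,\mathrm{polylog}\,n$ and depth $\mathrm{polylog}\,n$. Theorem 6.1 turns it into an End-of-Line instance of length $M$, where $n\le M\le n\log^an$ for some constant $a$.

If PPAD-ETH fails, this instance can be solved with probability $2/3$ in time
$$O\big(2^{M/\log^{a+c+1}M}\big)\le O\big(2^{n/\log^{c+1}n}\big).$$
This solves Ring-SIS with probability at least $2/3-2^{-n}$, contradicting the assumption. ∎

The usual dual attack gives a version of Theorem 1 for Ring-LWE.

**Corollary 6.5.** *Suppose that PPAD-ETH fails. Fix $c\ge1$ and primes $q=\Theta(\log^{c+1}n)$. Consider $w/n$ samples $(a_i,a_is+\eta_i)$ over $\mathbb F_q[X]/(X^n+1)$, with error coefficients independent and uniform in $\{-1,0,1\}$. For large $n$, these can be distinguished from uniform in time $2^{n/\log^cn}$, with advantage at least $2^{-n/\log^cn}$.*

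*Proof.* Write the samples as $b=A^{\mathsf T}s+\eta$. The blocks of $A$ are Toeplitz. As above, we can therefore find a solution $z$ from $A$ alone, with probability at least $1/2$ and within the time bound. Accept with probability $\frac12+\frac12\cos(2\pi\langle z,b\rangle/q)$. If no solution was found, toss a fair coin.

For uniform $b$, the cosine has mean zero. For real samples, $\langle z,b\rangle=\langle z,\eta\rangle$, so its mean is
$$\Big(\frac{1+2\cos(2\pi/q)}3\Big)^{\mathrm{wt}(z)}\ge e^{-O(w/q^2)}=e^{-O(nk^2/q)}=2^{-o(n/\log^cn)}.\qquad∎$$

## 7 Perfect zero knowledge from SIS

In this section we use Lemma 4.2 to construct commitments. A commitment is *perfectly hiding* if, for every message of the receiver, its distribution is the same for both bits. As in [GOS24], zero-knowledge simulators may run in expected polynomial time.

**Theorem 7.1.** *Suppose that, for some $\varepsilon>0$, SIVP is hard to approximate within $n^{3/2+\varepsilon}$ in the worst case. Then there is a two-message commitment scheme that is perfectly hiding and computationally binding. Moreover, every language in NP has a perfect zero-knowledge argument. The honest parties use fair coins and run in strict polynomial time, and the completeness error is $2^{-\Omega(n)}$.*

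Let $q$ be the least power of two that is at least $n^{1+\varepsilon}$. For large $n$, we have $q\ge\sqrt w\cdot n^{\varepsilon/3}$ and $\tilde O(\sqrt{wn})\le n^{3/2+\varepsilon}$. By Theorem 3.4, it is hard to find a solution for a uniform $A$.

Let $t:=2km$ be the length of $\tau$. Define
$$K:=2^{t-1}/q^n,\qquad E_s:=\{\tau: s\text{ escapes }A_\tau\}.$$
The integer $K$ is a power of two. By Lemma 4.4, for every $A$ and $s$,
$$(2^n-1)\,|E_s|\le2^{n+t}(2q)^{-4n}\le K. \tag{3}$$

The set $E_s$ is a product of $m$ subsets of $\{0,1\}^{2k}$. Each factor can be listed by testing $4q^2$ candidates. We can therefore compute $|E_s|$, and the element of any given rank, in polynomial time.

> **Construction 7.2.** The receiver sends a uniform $A\in\mathbb Z_q^{n\times w}$. To commit to a bit $b$, the sender takes one of two branches.
>
> **Main branch**, with probability $1-2^{-n}$:
>
> 1. Sample a uniform $\tau$, and a uniform $r\in\{0,1\}^m$ of parity $b$.
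> 2. Send $(\tau,A_\tau r)$. The opening is $r$.
>
> **Correction branch**, with probability $2^{-n}$, in which the sender has no opening:
>
> 1. Sample uniform $s\in\mathbb Z_q^n$ and $J\in\{0,\dots,K-1\}$.
> 2. If $J\ge(2^n-1)|E_s|$, send $\bot$ and stop. Otherwise, let $\tau$ be the element of $E_s$ of rank $J\bmod|E_s|$.
> 3. Sample uniform $r\in\{0,1\}^m$ and $c\in\mathbb Z_q^n$.
> 4. Send $(\tau,c)$ if $(-1)^b\sigma(r)\chi(\langle s,A_\tau r-c\rangle)=-1$. Otherwise send $\bot$.
>
> The receiver accepts $r\in\{0,1\}^m$ as an opening of $(\tau,c)$ to $b$ if $A_\tau r=c$ and $r$ has parity $b$.

**Lemma 7.3.** *Construction 7.2 is computationally binding and perfectly hiding, with completeness error $2^{-n}$.*

*Proof.* The main branch always gives a valid opening. Every sample space has size a power of two, so fair coins suffice.

**Binding.** If $r$ and $r'$ open the same commitment to different bits, then $r\ne r'$ and $A_\tau(r-r')=0$. By Lemma 4.4, $Z_\tau(r-r')$ is a solution for $A$.

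**Hiding.** Fix any $A$ and any pair $(\tau,c)$. Put $\kappa:=(1-2^{-n})2^{1-t-m}$. We compute the probability of sending $(\tau,c)$ when $b=0$, minus the probability when $b=1$.

The main branch contributes
$$\kappa\sum_r\sigma(r)\,\mathbf 1[A_\tau r=c]. \tag{4}$$

Now fix $s$ that escapes $A_\tau$. By (3), exactly $2^n-1$ values of $J$ select $\tau$. So the sender enters the correction branch and selects $(s,\tau)$ with probability
$$2^{-n}\cdot q^{-n}\cdot\frac{2^n-1}K=(1-2^{-n})\,2^{1-t}.$$
It then selects any given $(r,c)$ with probability $2^{-m}q^{-n}$. For $x\in\{-1,0,1\}$, we have $\mathbf 1[x=-1]-\mathbf 1[-x=-1]=-x$. The correction branch therefore contributes
$$-\kappa\,q^{-n}\sum_{s\text{ escapes }A_\tau}\ \sum_r\sigma(r)\,\chi(\langle s,A_\tau r-c\rangle). \tag{5}$$

By Lemma 4.2, (4) and (5) sum to zero. Every pair $(\tau,c)$ thus has the same probability under both bits. The only remaining message, $\bot$, then does too. ∎

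*Proof of Theorem 7.1.* The verifier sends $A$. The parties then run the three-colouring protocol of [GMW91] using Construction 7.2, repeated sequentially $n|E|$ times, where $E$ is the edge set.

In each round, the prover commits bit by bit to a randomly permuted colouring. It then opens the endpoints of an edge chosen by the verifier. The prover draws the permutation by rejection sampling, and aborts after $n$ failed trials. This event is independent of the witness, and the simulator reproduces it.

Completeness follows from a union bound. Computational soundness follows from binding by the standard argument [BCC88; Gol01, §4.8].

**Zero knowledge.** Fix the verifier's coins and the history before a round. We treat an invalid challenge as a request for a fixed edge.

The simulator guesses a uniform edge $e$. It gives the endpoints of $e$ uniform distinct colours, gives all other vertices a fixed colour, and commits honestly. If the verifier asks for $e$, it supplies the openings, or $\bot$ where it has none. Otherwise it rewinds and tries again.

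For each fixed $e$, consider all the commitments together with the openings at $e$. This tuple has the same distribution as for the real prover. Indeed, the colours at $e$ are identically distributed, and by Lemma 7.3 the other commitments do not depend on their bits.

One attempt therefore produces each view with exactly $1/|E|$ times its real probability. Conditioned on success, the simulation is perfect, and the expected number of attempts is $|E|$. ∎

## References

- [Ajt96] M. Ajtai. Generating hard instances of lattice problems. STOC 1996.
- [BaPR16] Y. Babichenko, C. Papadimitriou, A. Rubinstein. Can almost everybody be almost happy? ITCS 2016.
- [BCC88] G. Brassard, D. Chaum, C. Crépeau. Minimum disclosure proofs of knowledge. JCSS, 1988.
- [BCE+98] P. Beame, S. Cook, J. Edmonds, R. Impagliazzo, T. Pitassi. The relative complexity of NP search problems. JCSS, 1998.
- [BCH+22] N. Bitansky et al. PPAD is as hard as LWE and iterated squaring. TCC 2022.
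- [BFHS26] E. Batziou, J. Fearnley, A. Hollender, R. Savani. No polynomial-time algorithm for Tarski fixed points unless cryptographic assumptions fail. arXiv:2611.27977.
- [BiPR15] N. Bitansky, O. Paneth, A. Rosen. On the cryptographic hardness of finding a Nash equilibrium. FOCS 2015.
- [CDT09] X. Chen, X. Deng, S.-H. Teng. Settling the complexity of computing two-player Nash equilibria. JACM, 2009.
- [CFJW25] L. Chen, C. Freitag, Z. Jin, D. Wichs. Unambiguous SNARGs for P from LWE with applications to PPAD hardness. STOC 2025.
- [CK91] D. Cantor, E. Kaltofen. On fast multiplication of polynomials over arbitrary algebras. Acta Informatica, 1991.
- [DGP09] C. Daskalakis, P. Goldberg, C. Papadimitriou. The complexity of computing a Nash equilibrium. SICOMP, 2009.
- [DLM+26] F. Dupuis, R. Ligez, K. Medhioub, L. Salvail, L.-C. Thibodeau. Post-quantum perfect zero-knowledge arguments for NP from any one-way permutation. arXiv:2610.33185.
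- [EK69] P. van Emde Boas, D. Kruyswijk. A combinatorial problem on finite abelian groups III. Mathematisch Centrum, 1969.
- [FGG+26] N. Fleming et al. TFNP in the random oracle model. arXiv:2611.05308.
- [GG13] J. von zur Gathen, J. Gerhard. *Modern Computer Algebra*, third edition, 2013.
- [GH21] P. Goldberg, A. Hollender. The Hairy Ball problem is PPAD-complete. JCSS, 2021.
- [GKSZ20] M. Göös, P. Kamath, K. Sotiraki, M. Zampetakis. On the complexity of modulo-$q$ arguments and the Chevalley–Warning theorem. CCC 2020.
- [GMW91] O. Goldreich, S. Micali, A. Wigderson. Proofs that yield nothing but their validity. JACM, 1991.
- [Gol01] O. Goldreich. *Foundations of Cryptography: Basic Tools*, 2001.
- [GOS24] T. Gur, J. O'Connor, N. Spooner. Perfect zero-knowledge PCPs for #P. STOC 2024.
- [HNO+09] I. Haitner, M. Nguyen, S. J. Ong, O. Reingold, S. Vadhan. Statistically hiding commitments and statistical zero-knowledge arguments from any one-way function. SICOMP, 2009.
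- [JKKZ21] R. Jawale, Y. Kalai, D. Khurana, R. Zhang. SNARGs for bounded depth computations and PPAD hardness from sub-exponential LWE. STOC 2021.
- [LM06] V. Lyubashevsky, D. Micciancio. Generalized compact knapsacks are collision resistant. ICALP 2006.
- [LMM03] R. Lipton, E. Markakis, A. Mehta. Playing large games using simple strategies. EC 2003.
- [LMPR08] V. Lyubashevsky, D. Micciancio, C. Peikert, A. Rosen. SWIFFT: a modest proposal for FFT hashing. FSE 2008.
- [MP13] D. Micciancio, C. Peikert. Hardness of SIS and LWE with small parameters. CRYPTO 2013.
- [NOVY98] M. Naor, R. Ostrovsky, R. Venkatesan, M. Yung. Perfect zero-knowledge arguments for NP using any one-way permutation. J. Cryptology, 1998.
- [Ols69] J. Olson. A combinatorial problem on finite abelian groups I. J. Number Theory, 1969.
- [Pap94] C. Papadimitriou. On the complexity of the parity argument and other inefficient proofs of existence. JCSS, 1994.
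- [PR06] C. Peikert, A. Rosen. Efficient collision-resistant hashing from worst-case assumptions on cyclic lattices. TCC 2006.
- [Rub16] A. Rubinstein. Settling the complexity of computing approximate two-player Nash equilibria. FOCS 2016.
- [SIS26] *PPAD hardness from SIS*. Manuscript, 2026, as cited in [BFHS26].
- [Wag02] D. Wagner. A generalized birthday problem. CRYPTO 2002.
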